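\documentclass{amsart}
\usepackage{amscd}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\MSpec}{MSpec}
\DeclareMathOperator{\Tor}{Tor}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{DilationThm}[equation]{Dilation Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[$K$-theory of toric schemes over $K$-regular rings]
{The $K$-theory of toric schemes over $K$-regular rings:
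a short proof of the Dilation Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Corti\~nas, Haesemeyer, Walker and
Weibel that $K$-theory and homotopy $K$-theory of a toric scheme agree in
the limit over a sequence of dilations. Its affine case is Gubeladze's
nilpotence conjecture. The proof is an induction on the number of generators
of a monoid, based on Suslin's excision theorem and the cohomology of the
projective line. It applies to every $K$-regular coefficient ring,
commutative or not.
\end{abstract}

\maketitle

\section*{Introduction}

A commutative monoid $A$ has a natural endomorphism $\theta_c(a)=a^c$ for
every integer $c\ge2$, its \emph{dilation} by $c$. Dilations act on the
monoid ring $\Lambda[A]$ over any ring $\Lambda$, and hence on its
$K$-groups. Gubeladze conjectured that, for a regular commutative ring
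$\Lambda$, repeated dilation moves every element of $K_*(\Lambda[A])$ into
$K_*(\Lambda)$, under the assumptions on $A$ made below. We prove the
conjecture in the following form.

\begin{DilationThm}\label{intro-affine}
Let $\Lambda$ be a $K$-regular ring and $\fc=(c_1,c_2,\dots)$ a sequence of
integers $\ge2$. If $A$ is a submonoid of a torsionfree abelian group, and
$1$ is the only unit of $A$, then
\[
K_*(\Lambda)\longrightarrow
\varinjlim\nolimits_{\theta_{c_i}}K_*(\Lambda[A])
\]
is an isomorphism.
\end{DilationThm}

Here a unital associative ring $\Lambda$ is \emph{$K$-regular} if
$K_n(\Lambda)\cong K_n(\Lambda[t_1,\dots,t_m])$, via the inclusion, for all
$n\in\Z$ and $m\ge0$.

Gubeladze settled his conjecture for simplicial monoids (see \cite{Gu03}),
and for regular $\Q$-algebras \cite{Gu05,Gu08}. Corti\~nas, Haesemeyer,
Walker and Weibel found another proof over fields of characteristic zero
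\cite{chww-toric}, extended it to regular rings containing a field
\cite{chww-p}, and finally reached all regular commutative rings in
\cite{chww}. Theorem 0.1 of \cite{chww} is Theorem \ref{intro-affine} for
five classes of rings: regular commutative rings, commutative
$C^*$-algebras, and three classes of regular or $K$-regular algebras that are
flat over a suitable base. All of these rings are $K$-regular.

The main theorem of \cite{chww} is a global statement about monoid schemes,
which include the toric ones. For such a scheme $X$, it compares the
$K$-theory $K(X_\Lambda)$ with the homotopy $K$-theory $KH(X_\Lambda)$; these
spectra are defined in Section \ref{sec:background}. The next result contains
that theorem \cite[Theorem 0.2]{chww}. It needs no base ring for $\Lambda$,
and no separation hypothesis on $X$.

\begin{thm}\label{intro-global}
Let $\Lambda$ be a $K$-regular ring and $\fc=(c_1,c_2,\dots)$ a sequence of
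integers $\ge2$. For every partially cancellative torsionfree monoid scheme
$X$ of finite type,
\[
\varinjlim\nolimits_{\theta_{c_i}}K_*(X_\Lambda)\longrightarrow
\varinjlim\nolimits_{\theta_{c_i}}KH_*(X_\Lambda)
\]
is an isomorphism.
\end{thm}

The proof in \cite{chww}, the only earlier one we know in this generality,
uses resolution of singularities along normally flat centers and $cdh$
descent. It passes to cyclic homology and topological cyclic homology by the
theorems of Goodwillie, McCarthy, Corti\~nas and Geisser--Hesselholt, computes
with the cyclic bar construction, and has a separate argument for finite
residue fields. We use none of this, nor any previously known case of the
theorem. Call a monoid $A$ \emph{negligible} if the fiber of
$K(\Lambda[A])\to KH(\Lambda[A])$ vanishes in the limit over $\fc$. The
argument has four steps.

\smallskip
\noindent{\bf Step 1.} In the limit, a principal ideal $aA$ satisfies
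excision, by Suslin's theorem. This allows us to discard the $a$-torsion of
$A$, at the cost of two monoids in which $a=0$ (Section \ref{sec:excision}).
The use of excision after dilation is due to Gubeladze, who applied the
Suslin--Wodzicki theorem \cite{SW} to interior ideals of cancellative monoids;
see \cite[Section 3]{Gu03}. We adapt his observation to monoids that need not
be cancellative. Perfect rings behave in a similar way; compare
\cite[Section 4]{KM}.

\smallskip
\noindent{\bf Step 2.} For nonzero $a,b$ in a cancellative monoid $A$, consider
the hypersurface $aT_1=bT_0$ in the projective line over $\Z[A]$. Pullback to it
is split injective on $K$-theory. So $A$ is negligible if the two charts of the
hypersurface and their intersection are (Section \ref{sec:transfer}). The
hypersurface is the derived blow-up of $(a,b)$, and the splitting is the easy
part of the blow-up formula of Thomason \cite{Th} and
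Kerz--Strunk--Tamme \cite{KST}; we prove it directly.

\smallskip
\noindent{\bf Step 3.} Take $a$ and $b$ to be two generators of $A$. Setting
either one equal to zero lowers the number of generators. By Step 1 and
induction, the charts may therefore be replaced by $A[b/a]$ and $A[a/b]$. On a
relation among the generators, this performs one step of the Euclidean
algorithm, and the process terminates (Section \ref{sec:induction}). Such
substitutions go back to Zariski's Perron transforms \cite{Zar}; our measure
of progress is the one in Zeillinger's solution of Hironaka's polyhedra
game \cite{Zei}.

\smallskip
\noindent{\bf Step 4.} The global theorem follows from the affine one by
Mayer--Vietoris, as in \cite[Proposition 4.7]{Gu03}
(Section \ref{sec:main}).

\smallskip
The new point is the induction of Step 3, which combines Steps 1 and 2 so that
no computation in any homology theory is required.

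\medskip
\noindent{\bf Notation.} The ring $\Lambda$ and the sequence $\fc$ are fixed
throughout. We write $K$ for nonconnective $K$-theory and $F$ for the homotopy
fiber of $K\to KH$. A superscript $\fc$ denotes the (homotopy) colimit along
$\theta_{c_1},\theta_{c_2},\dots$. For a monoid $A$ we put
$\cF(A)=F(\Lambda[A])$, so that $A$ is negligible when $\cF^\fc(A)\simeq\ast$.

\smallskip
\noindent{\bf Monoid terminology.} We follow \cite[Section 1]{chww-p}. Except
in Theorem \ref{intro-affine}, monoids are commutative and have a zero
element, which is identified with $0$ in $\Lambda[A]$. We allow the monoid
$\{0\}$, in which $0=1$. Adjoining a zero to $G$ gives $G_+$. For an ideal
$I$, the monoid $A/I$ is $A$ with $I$ collapsed to $0$. We write $A[t]$ and
$A[t^{\pm1}]$ for the result of freely adjoining an element or a unit. A
monoid is \emph{cancellative} if multiplication by each nonzero element is
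injective. It is \emph{partially cancellative torsionfree} (pctf) if it has
the form $C/I$ with $C\subseteq G_+$ and $G$ a torsionfree abelian group.

A \emph{monoid scheme} is glued from the prime spectra $\MSpec(A)$ of monoids.
It is \emph{pctf of finite type} if it has finitely many points and its stalks
are finitely generated pctf monoids. Its realization $X_\Z$ is glued in the
same way from the schemes $\Spec\Z[A]$. Dilations act on $X$ through its
structure sheaf and fix its points.

\section{Background on $K$-theory}\label{sec:background}

This section lists everything we quote about $K$-theory. None of it concerns
monoids or dilations.

\subsection*{Rings}
The functors $K$ and $KH$, and therefore $F$, commute with filtered colimits
of rings. If $R=R_0\oplus R_1\oplus\cdots$ is a graded ring, then
$KH(R_0)\simeq KH(R)$. If $\Lambda$ is $K$-regular then
$F(\Lambda)\simeq\ast$; moreover $\Lambda[t]$ is $K$-regular, and so is
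$\Lambda[t^{\pm1}]$, by the Fundamental Theorem. See \cite{WKH} and
\cite[IV.12 and V.8]{WK}. Thus
\begin{equation}\label{eq:laurent}
F(\Lambda[s_1^{\pm1},\dots,s_l^{\pm1},t_1,\dots,t_m])\simeq\ast
\qquad\text{if $\Lambda$ is $K$-regular.}
\end{equation}

\subsection*{Excision}
A nonunital ring $I$, with unitalization $\tilde I=\Z\ltimes I$, is
\emph{Tor-unital} if $\Tor_i^{\tilde I}(\Z,\Z)=0$ for all $i>0$.

\begin{thm}[Suslin, Weibel]\label{thm:suslin}
Suppose that a ring homomorphism $R\to R'$ maps a two-sided ideal $I$
isomorphically onto a two-sided ideal $I'$, and that $I$ is Tor-unital. Then
$F$ takes the square formed by $R$, $R'$, $R/I$ and $R'/I'$ to a homotopy
cartesian square.
\end{thm}

The corresponding statement for $K$ is \cite[Theorem A]{Sus}; Tamme has given
a short proof \cite[Theorem 1]{Tam}. For $KH$ it holds with no condition on
$I$, by \cite[Theorem 2.1]{WKH}.

\subsection*{Schemes with coefficients}
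Each of $E=K$, $KH$, $F$ extends to a functor on small dg categories which
inverts Morita equivalences and takes exact sequences to fibration sequences.
For $K$ see \cite[Section 5]{Kel}; the case of $KH$ follows, since
$KH(-)=|K(-\otimes\Z[\Delta^\bullet])|$. For a Noetherian scheme $S$, flat over
$\Z$, with dg category of perfect complexes $\perf(S)$, set
\[
E(S_\Lambda)=E\bigl(\perf(S)\otimes^L_\Z\Lambda\bigr).
\]
This has the following standard properties.
\begin{enumerate}
\item[(S1)] If $S=\Spec R$, then $E(S_\Lambda)\simeq E(R\otimes_\Z\Lambda)$,
naturally in $R$.
\item[(S2)] Up to homotopy, $E(S_\Lambda)$ is functorial for dg quasi-functors
between the categories $\perf(S)$, such as derived pullbacks and those derived
pushforwards that preserve perfect complexes.
\item[(S3)] If $S=U\cup V$ is an open cover, then $E(S_\Lambda)$ is the
homotopy pullback of $E(U_\Lambda)$ and $E(V_\Lambda)$ over
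$E((U\cap V)_\Lambda)$.
\end{enumerate}
The first two come from Morita invariance. The third is the Mayer--Vietoris
theorem of \cite[8.1]{TT}, whose proof applies because
$-\otimes^L_\Z\Lambda$ preserves Morita equivalences and exact sequences of dg
categories \cite[1.6.3]{Dr}.

For a monoid scheme $X$ of finite type, $E(X_\Lambda)$ means $E(S_\Lambda)$
with $S=X_\Z$. By (S1) and (S3), it is obtained from the spectra
$E(\Lambda[A])$ by Zariski descent, so it agrees with the spectrum used in
\cite{chww}.

\section{Excision for dilated monoids}\label{sec:excision}

Here the ring $\Lambda$ is arbitrary. Our aim is the following statement.

\begin{prop}\label{prop:excision}
Let $a$ be an element of a monoid $A$, and let $B$ be the image of $A$ in
$A[1/a]$. If $A/aA$ and $B/aB$ are negligible, then
$\cF^\fc(A)\to\cF^\fc(B)$ is a weak equivalence.
\end{prop}

We first isolate the ring theory involved.

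\begin{lem}\label{lem:torunital}
Let $a_0,a_1,\dots$ be central nonzerodivisors in a ring $R$, with
$a_n=a_{n+1}^{c_{n+1}}$ for all $n$. Then $I=\bigcup_n a_nR$ is Tor-unital.
\end{lem}

\begin{proof}
Since $c_{n+1}\ge2$, we have $a_n=a_{n+1}d_n$ with
$d_n=a_{n+1}^{c_{n+1}-1}\in I$. The maps $\tilde I\to I$, $z\mapsto a_nz$,
therefore define a map of right $\tilde I$-modules
\[
\varinjlim\bigl(\tilde I\xrightarrow{\ d_0\ }\tilde I\xrightarrow{\ d_1\ }
\tilde I\longrightarrow\cdots\bigr)\longrightarrow I.
\]
For $x\in R$ we have $a_nx=a_{n+1}(d_nx)$ with $d_nx\in I$. So the map is
onto, and $I=I^2$. If $z\in\tilde I$ and $a_nz=0$, then $a_{n+1}$ kills the
element $d_nz$ of $I\subseteq R$, whence $d_nz=0$. So the map is injective,
and $I$ is flat over $\tilde I$. Now
$0\to I\to\tilde I\to\Z\to0$ is a flat resolution of $\Z$, and
$I\otimes_{\tilde I}\Z=I/I^2=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:excision}]
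For any monoid $M$ we have $\cF^\fc(M)\simeq F(\Lambda[M^\fc])$. Dilations
preserve $aA$ and $aB$. Their colimits are ideals $J\subseteq A^\fc$ and
$J'\subseteq B^\fc$, with quotients $(A/aA)^\fc$ and $(B/aB)^\fc$.

We claim that $J\to J'$ is bijective. It is onto because $aA\to aB$ is.
Suppose that $ax$ and $ay$ in $aA$ have the same image in $B$. Then
$a^qx=a^qy$ for all large $q$. Replacing one factor $x$ by $y$ at a time, we
get $a^qx^q=a^qy^q$, that is, $\theta_q(ax)=\theta_q(ay)$ for all large $q$.
Hence $ax$ and $ay$ become equal in the colimit, which proves the claim.

Let $a_n\in B^\fc$ be the class of $a$ in the $n$-th term of the direct system
$(n\ge0)$. Then $a_n=a_{n+1}^{c_{n+1}}$ and $J'=\bigcup_n a_nB^\fc$.
Multiplication by $a$ is injective on $B\subseteq A[1/a]$, so multiplication
by $a_n$ is injective on $B^\fc$. Thus $a_n$ is a central nonzerodivisor of
$\Lambda[B^\fc]$, and $\Lambda[J]\cong\Lambda[J']$ is Tor-unital by
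Lemma \ref{lem:torunital}. By Theorem \ref{thm:suslin}, the square
\[
\begin{CD}
\cF^\fc(A) @>>> \cF^\fc(A/aA)\\
@VVV @VVV\\
\cF^\fc(B) @>>> \cF^\fc(B/aB)
\end{CD}
\]
is homotopy cartesian. Its right-hand terms are contractible by hypothesis.
\end{proof}

\section{A hypersurface in the projective line}\label{sec:transfer}

The ring $\Lambda$ is still arbitrary. Given elements $a,b$ of a monoid $A$,
we define three monoids by generators and relations:
\begin{equation}\label{eq:charts}
\begin{gathered}
A_1=A[t]/(at=b),\qquad A_2=A[t^{-1}]/(a=bt^{-1}),\\
A_{12}=A[t^{\pm1}]/(at=b).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:transfer}
Let $A$ be finitely generated and cancellative, and let $a,b\in A$ be nonzero.
If $A_1$, $A_2$ and $A_{12}$ are negligible, then so is $A$.
\end{prop}

\begin{proof}
Put $S=\Spec\Z[A]$. Let $Y\subset\bP^1_S$ be the closed subscheme
$aT_1-bT_0=0$, with projection $\pi\colon Y\to S$. In the coordinate
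$t=T_1/T_0$, its two standard charts are $\Spec\Z[A_1]$ and $\Spec\Z[A_2]$,
and they meet in $\Spec\Z[A_{12}]$. In particular $Y$ is flat over $\Z$.

As $a$ and $b$ are nonzerodivisors of $\Z[A]$, the equation of $Y$ is a
nonzerodivisor on both charts of $\bP^1_S$. This gives an exact sequence
\[
0\to\cO_{\bP^1_S}(-1)\to\cO_{\bP^1_S}\to\cO_Y\to0.
\]
Hence pushforward along $Y\subset\bP^1_S$ preserves perfect complexes. So does
pushforward along $\bP^1_S\to S$, and therefore so does $R\pi_*$. Since
$\cO(-1)$ has no cohomology on $\bP^1_S$, the sequence also shows that
$\cO_S\to R\pi_*\cO_Y$ is a quasi-isomorphism. By the projection formula,
$R\pi_*L\pi^*\simeq\mathrm{id}$ on $\perf(S)$. By (S2), the map
$\pi^*\colon F(S_\Lambda)\to F(Y_\Lambda)$ has a left inverse.

Using (S1) and (S3), we conclude that the canonical map
\[
\cF(A)\longrightarrow\cF(A_1)\times^h_{\cF(A_{12})}\cF(A_2)
\]
is injective on homotopy groups. This map is induced by a commutative square
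of monoids, so it commutes with dilations. (We do not need the left inverse to
do so.) Sequential colimits preserve injections of abelian groups and homotopy
pullbacks of spectra. Hence $\pi_*\cF^\fc(A)$ injects into the homotopy groups
of $\cF^\fc(A_1)\times^h_{\cF^\fc(A_{12})}\cF^\fc(A_2)$, which are zero.
\end{proof}

\begin{ex}
The monoids \eqref{eq:charts} need not be cancellative. Let $A$ be generated
by $a,b,x,y$ subject to $ax=by$. In $A_1$ we have $ax=aty$, but $x\ne ty$.
This is why Proposition \ref{prop:excision} is stated for all monoids.
\end{ex}

\section{Induction on the number of generators}\label{sec:induction}

We count generators modulo a group of units.

\begin{defn}\label{def:width}
A monoid has \emph{width $\le r$} if it is isomorphic to $C/I$, where $I$ is
an ideal of $C$, and $C\subseteq G_+$ is generated by $0$, a subgroup
$\Gamma\subseteq G$ and elements $g_1,\dots,g_r\in G$, for some finitely
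generated free abelian group $G$.
\end{defn}

Such a $C$ is finitely generated. Taking $g_r=1$ shows that width $\le r-1$
implies width $\le r$. If $A$ has width $\le r$, then $A[t]$ has width
$\le r+1$ and $A[t^{\pm1}]$ has width $\le r$.

\begin{lem}\label{lem:drop}
If $A=C/I$ is as in Definition \ref{def:width}, then each $A/g_kA$ has width
$\le r-1$, with the same $\Gamma$ and the generators $g_j$, $j\ne k$.
\end{lem}

\begin{proof}
Let $C'\subseteq C$ be generated by $0$, $\Gamma$ and the $g_j$ with $j\ne k$.
Then $C=C'\cup g_kC$, so $A/g_kA=C'/\bigl(C'\cap(I\cup g_kC)\bigr)$.
\end{proof}

\begin{thm}\label{thm:affine}
If $\Lambda$ is $K$-regular, then every finitely generated pctf monoid is
negligible.
\end{thm}

\begin{proof}
Write the monoid as $C/I$, and replace $C$ by the submonoid generated by lifts
of finitely many generators. This shows that it has width $\le r$ for some
$r$. We prove by induction on $r$ that all monoids $A=C/I$ of width $\le r$
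are negligible. If $r=0$, then $\Lambda[A]$ is zero or a Laurent polynomial
ring over $\Lambda$, and \eqref{eq:laurent} applies. Assume now that $r\ge1$
and that all monoids of width $\le r-1$ are negligible.

\smallskip
\noindent\emph{Case 1: $I\ne\{0\}$.} Put $I_0=I$, and for $1\le k\le r$ put
\[
I_k=\{x\in C:\ g_k^mx\in I_{k-1}\text{ for some }m\ge0\}.
\]
Since $C$ is cancellative, $C/I_k$ is the image of $C/I_{k-1}$ in its
localization at $g_k$. By Lemma \ref{lem:drop}, the quotients of both monoids
by $g_k$ are negligible. Proposition \ref{prop:excision} gives
\[
\cF^\fc(C/I_0)\simeq\cF^\fc(C/I_1)\simeq\dots\simeq\cF^\fc(C/I_r).
\]
The nonzero ideal $I$ contains a monomial in $g_1,\dots,g_r$. Hence
$1\in I_r$, so $C/I_r=\{0\}$ and $A$ is negligible.

\smallskip
\noindent\emph{Case 2: $A=C$.} If the $g_k$ are linearly independent in
$G/\Gamma$, then $\Lambda[A]$ is a polynomial ring over $\Lambda[\Gamma]$,
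and \eqref{eq:laurent} applies. Otherwise there is a relation
\[
g_1^{n_1}\cdots g_r^{n_r}\in\Gamma,\qquad 0\ne n=(n_1,\dots,n_r)\in\Z^r.
\]
Let $\ell(n)=\max_k n_k-\min_k n_k$, and let $e(n)$ be the number of indices
$k$ at which the maximum or the minimum is attained. We use a second
induction, on the pair $(\ell(n),e(n))\in\N^2$ in the lexicographic order.

Suppose that no two of the $n_k$ have opposite signs. Then any $g_k$ with
$n_k\ne0$ is a unit of $A$ and can be absorbed into $\Gamma$. So $A$ has width
$\le r-1$ and is negligible.

Otherwise, renumber so that $n_1=\min_k n_k<0<n_2=\max_k n_k$. Set $a=g_1$,
$b=g_2$ and $u=b/a\in G$. Consider the following submonoids of $G_+$, listed
with their groups and generators:
\[
\begin{array}{lll}
B_1=A[u]: & \Gamma, & a,\ u,\ g_3,\dots,g_r;\\[2pt]
B_2=A[u^{-1}]: & \Gamma, & u^{-1},\ b,\ g_3,\dots,g_r;\\[2pt]
B_{12}=A[u^{\pm1}]:\quad & \Gamma\cdot u^{\Z},\quad & a,\ g_3,\dots,g_r.
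\end{array}
\]
The last has width $\le r-1$, so it is negligible. Since
\[
a^{n_1}b^{n_2}=a^{n_1+n_2}u^{n_2}=(u^{-1})^{n_1}b^{n_1+n_2},
\]
the generators of $B_1$ and $B_2$ satisfy relations with the nonzero exponent
vectors
\[
(n_1+n_2,\,n_2,\,n_3,\dots,n_r)\quad\text{and}\quad
(n_1,\,n_1+n_2,\,n_3,\dots,n_r).
\]
In each vector, one extreme entry of $n$ has been replaced by $n_1+n_2$, which
lies strictly between $n_1$ and $n_2$. So either $\ell$ has dropped, or $\ell$
is unchanged and $e$ has dropped. By the second induction, $B_1$ and $B_2$ are
negligible.

It remains to compare these three monoids with the monoids \eqref{eq:charts}.
Let $D=A/(aA\cup bA)$; it has width $\le r-2$ by Lemma \ref{lem:drop}, applied
twice. In the relation $at=b$, inverting $a$ forces $t=u$, while setting $a=0$
forces $b=0$ and leaves $t$ free. The relation $a=bt^{-1}$ behaves
symmetrically. This gives the following table.
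\[
\begin{array}{c|c|c|c}
M & z & \text{image $B$ of $M$ in $M[1/z]$} & M/zM\\ \hline
A_1 & a & B_1 & D[t]\\
A_2 & b & B_2 & D[t^{-1}]\\
A_{12} & a & B_{12} & D[t^{\pm1}]
\end{array}
\]
In each row, $M/zM$ has width $\le r-1$. So does $B/zB$, by
Lemma \ref{lem:drop}, because $z$ is one of the listed generators of $B$. Both
quotients are therefore negligible, and Proposition \ref{prop:excision} yields
$\cF^\fc(M)\simeq\cF^\fc(B)\simeq\ast$. Thus $A_1$, $A_2$ and $A_{12}$ are
negligible. By Proposition \ref{prop:transfer}, so is $A$.
\end{proof}

\section{Main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
If $\Lambda$ is $K$-regular and $X$ is a pctf monoid scheme of finite type,
then $K^\fc(X_\Lambda)\to KH^\fc(X_\Lambda)$ is a weak equivalence.
\end{thm}

\begin{proof}
We show that $F^\fc(X_\Lambda)\simeq\ast$ by induction on the number of points
of $X$; the empty scheme is trivial. If $X=\MSpec(A)$, then $A$ is the stalk
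at the closed point, so it is finitely generated and pctf, and
Theorem \ref{thm:affine} applies. If $X$ is not affine, choose an affine open
cover with as few members as possible. Let $U$ be one member and $V$ the union
of the others. Then $U$, $V$ and $U\cap V$ have fewer points than $X$, and are
preserved by dilations. The colimit of the squares (S3) for
$X_\Z=U_\Z\cup V_\Z$ exhibits $F^\fc(X_\Lambda)$ as a homotopy pullback of
contractible spectra.
\end{proof}

Taking homotopy groups gives Theorem \ref{intro-global}.

\begin{proof}[Proof of Theorem \ref{intro-affine}]
Since $K$-theory commutes with filtered colimits, we may assume that $A$ is
generated by finitely many elements $g_k\ne1$. As $A$ has no nontrivial units,
no nonempty product of the $g_k$ equals $1$. By Gordan's theorem on linear
inequalities, there is a homomorphism $A\to\N$ that is positive on every
$g_k$. It makes $\Lambda[A]$ a graded ring with $\Lambda$ in degree zero, so
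\[
K_*(\Lambda)\cong KH_*(\Lambda)\cong KH_*(\Lambda[A]).
\]
Dilations fix $\Lambda$, and hence act trivially on these groups. Finally,
Theorem \ref{thm:affine} for the pointed monoid $A_+$ identifies
$\varinjlim K_*(\Lambda[A])$ with $\varinjlim KH_*(\Lambda[A])$.
\end{proof}

\begin{rem}
Theorems 0.1 and 0.2 of \cite{chww} are stated for rings in five classes,
labeled (a)--(e). Those in (a) and (c) are regular Noetherian, hence
$K$-regular by the theorems of Bass and Quillen (see \cite[V.6.3]{WK}). Those
in (b) are the commutative $C^*$-algebras, which are $K$-regular by
\cite[Theorem 8.1]{CT}; this is also how they enter \cite{chww}. Those in (d)
and (e) are $K$-regular by assumption. So all five cases of both theorems
follow from the results above.
\end{rem}

\end{document}
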